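# The separable quotient problem has the consistency strength of an ω-Erdős cardinal

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let SQP be the statement that every infinite-dimensional Banach space has an infinite-dimensional separable quotient. We construct a counterexample to SQP from any algebra on the continuum with no infinite free subset. Hence SQP fails whenever $\mathfrak c<\aleph_\omega$, and in particular under PFA and Martin's Maximum. We also prove that SQP is equiconsistent with an $\omega$-Erdős cardinal, and that SQP together with $\mathfrak c=\aleph_{\omega+1}$ is equiconsistent with a measurable cardinal.

## 1. Introduction

Banach spaces are real, and "separable quotient" means infinite-dimensional separable quotient.

Ben Yaacov and Iovino [4] and Eagle [8] showed that a quotient map that lowers density is elementarily equivalent, even in an infinitary logic, to a quotient map onto a separable space. Behind those results lies the problem attributed to Banach and Mazur: does the given space itself have a separable quotient?

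**Previous results.** The answer is positive for dual spaces (Argyros, Dodos and Kanellopoulos [2]) and for spaces of density less than $\mathfrak b$ (Saxon and Sánchez Ruiz [21]). Relative to large cardinals, it is consistently positive for all spaces of density at least $\aleph_\omega$ (Dodos, López-Abad and Todorcevic [7]).

The strongest result is due to OpenAI [19]: SQP fails under CH, and SQP holds if $\mathfrak c$ is real-valued measurable. Johnson observed that CH is necessary for that particular counterexample; see [1]. These results leave open whether SQP needs large cardinals, and whether it follows from forcing axioms or even from the failure of CH. We answer these questions.

**New results.** An *algebra* on an infinite cardinal $\kappa$ is a countable family of finitary operations on $\kappa$. A set $I\subseteq\kappa$ is *free* if no $\alpha\in I$ belongs to the subalgebra generated by $I\setminus\{\alpha\}$. The *free subset property* $\mathrm{Fr}(\kappa)$ says that every algebra on $\kappa$ has an infinite free set. The *$\omega$-Erdős cardinal* is the least $\kappa$ with $\kappa\to(\omega)^{<\omega}_2$.

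**Theorem A.** *If $\mathrm{Fr}(\mathfrak c)$ fails, then SQP fails. In particular, SQP implies that $\mathfrak c>\aleph_\omega$ and that the constructible universe $\mathbf L$ has an $\omega$-Erdős cardinal.*

PFA and Martin's Maximum imply $\mathfrak c=\aleph_2$, so both refute SQP.

**Theorem B.** *Let $\kappa$ be a strong limit cardinal, either regular or of countable cofinality, such that $\mathrm{Fr}(\kappa)$ holds. Then SQP holds after adding $\kappa$ random reals.*

**Theorem C.**

1. *ZFC + SQP is equiconsistent with ZFC + "there is an $\omega$-Erdős cardinal".*
2. *ZFC + SQP + $\mathfrak c=\aleph_{\omega+1}$ is equiconsistent with ZFC + "there is a measurable cardinal".*

**Theorem D.** *If there is a nonmeagre set of reals of size $\aleph_1$, then some Banach space of density $\aleph_1$ has no separable quotient.*

**Method and credit.** As in [19], we build a dual space whose infinite-dimensional subspaces all have nonseparable duals, and then change its predual. The change of predual in Section 8 and the idea of Lemma 9.1 come from [19]. Our norm is in the tradition of Schlumprecht [22], Gowers–Maurey [10] and Gowers [9], and its sums of segments resemble Hagler's [11].

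The construction in [19] uses a coding from [3] that is specific to $\omega_1$. We replace it by the following requirement: each term of a special sequence must be small on every subalgebra that does not contain the supports of the preceding terms.

The main task is to find such terms in every subspace. We prove that the norm has norming functionals that are local with respect to subalgebras (Section 4). We then pass to a minimal subalgebra and average (Section 7), using estimates that can be iterated indefinitely (Sections 5 and 6).

## 2. Free sets

Call the subalgebras of an algebra *closed sets*, and let $\operatorname{cl}F$ be the closed set generated by $F$. The closed sets are stable under intersection and form a compact subset of $\{0,1\}^\kappa$. We use the following known facts.

- **(F1)** $\mathrm{Fr}(\aleph_n)$ fails for every $n<\omega$ [17]. The least $\kappa$ with $\mathrm{Fr}(\kappa)$ is weakly inaccessible or has cofinality $\omega$, and $\mathrm{Fr}(\aleph_\omega)$ yields an inner model with a measurable cardinal [15].
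- **(F2)** GCH + $\mathrm{Fr}(\aleph_\omega)$ is consistent relative to a measurable cardinal [15, 6]; see also [7, §§3–4].
- **(F3)** The $\omega$-Erdős cardinal is inaccessible, and every algebra on it has an increasing sequence $(\alpha_n)_{n<\omega}$ of indiscernibles [14]. The set $\{\alpha_{2n}:n<\omega\}$ is then free.

The next two lemmas are also essentially known [5, 15].

**Lemma 2.1.** *If $\mathrm{Fr}(\kappa)$ fails, some algebra on $\kappa$ has no infinite strictly decreasing sequence of closed sets.*

*Proof.* Take an algebra with no infinite free set. Add Skolem functions so that closed sets are elementary substructures of that algebra expanded by $<$. Suppose $A_0\supsetneq A_1\supsetneq\cdots$ are closed, and put $\alpha_n=\min(A_n\setminus A_{n+1})$.

Choose an increasing subsequence of $(\alpha_n)$. It is not free, so one of its members satisfies $\alpha_n=\tau(\bar\beta,\bar\gamma)$, where $\tau$ is a term, $\bar\beta<\alpha_n$ and $\bar\gamma\in A_{n+1}$. By elementarity we may replace $\bar\beta$ by a tuple from $A_n\cap\alpha_n\subseteq A_{n+1}$. Then $\alpha_n\in A_{n+1}$, a contradiction. ∎

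**Lemma 2.2.** *If $\mathrm{Fr}(\kappa)$ holds, then $\kappa\to(\omega)_2^{<\omega}$ holds in $\mathbf L$.*

*Proof.* Otherwise let $\chi$ be the $<_{\mathbf L}$-least colouring witnessing the failure. Both $\kappa$ and $\chi$ are definable in $\mathbf L_{\lambda}$, where $\lambda=(\kappa^+)^{\mathbf L}$. Let $M(I)$ be the definable closure of $I$ in this structure.

By $\mathrm{Fr}(\kappa)$ there is an infinite $I\subseteq\kappa$ with $\alpha\notin M(I\setminus\{\alpha\})$ for all $\alpha\in I$. Choose such an $I$ for which the ordinals of $M(I)$ have least order type, and fix $\alpha\in I$. By condensation, $M(I)\cong M(I\setminus\{\alpha\})$. This gives an elementary $e:M(I)\to M(I)$ that moves $\alpha$.

Let $\gamma_0$ be the least ordinal moved, and put $\gamma_m=e^m(\gamma_0)<\kappa$. For all $m$ and $n$, the model $M(I)$ satisfies
$$\chi(s\cup\{\gamma_m,\dots,\gamma_{m+n}\})=\chi(s\cup\{\gamma_{m+1},\dots,\gamma_{m+n+1}\})\quad\text{for all finite }s\subseteq\gamma_m.$$
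For $m=0$ this holds because $e$ fixes $s$. The general case follows by applying $e^m$. Repeated shifts show that $\{\gamma_m:m<\omega\}$ is homogeneous. By absoluteness of well-foundedness, $\chi$ has an infinite homogeneous set in $\mathbf L$, a contradiction. ∎

## 3. The norm

**In Sections 3–8, fix an infinite $\kappa\le\mathfrak c$ and an algebra on $\kappa$ with no infinite strictly decreasing sequence of closed sets.**

Let $c_{00}=c_{00}(\kappa)$, with unit vectors $e_\alpha$. Its elements also act as functionals by the usual pairing. For $A\subseteq\kappa$, write $Ax$ for $1_A\cdot x$. Write $x<y$ if the support of $x$ lies below that of $y$. A *block sequence* is a sequence $x_1<x_2<\cdots$ of nonzero vectors in $c_{00}$.

The letter $E$ always denotes an interval of $\kappa$, and $R$ a closed set. A *window* is a set $E\cap R$. For a seminorm $q$, put
$$V_nq(x)=\sup\Big\{\Big(\sum_{i\le n}q(E_ix)^2\Big)^{1/2}:E_1<\dots<E_n\Big\},$$
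where empty intervals are allowed.

### Parameters

Choose positive rationals $\theta_j$ and perfect squares $n_j$, in the order $\theta_1,n_1,\theta_2,n_2,\dots$, so that:

- **(P1)** $\theta_1=1/100$, $\ \theta_{j+1}\le\theta_j/2$, and $2n_j^{n_j+2}\theta_{j+1}\le8^{-j}$.
- **(P2)** $n_j\ge(2^j/\theta_j)^{4j}$ and $n_{j+1}\ge n_j^{n_j+1}$.
- **(P3)** If $j\ge2$, $m=n_{j-1}$ and $\beta=1/(2\log_2m)$, then $m/n_j+m^3\theta_j^{-2}n_j^{-2\beta}\le8^{-j}$.

Put $\theta_0=1$ and $\rho=\sum_{j\ge1}\theta_j\le1/50$. Then $\sum_{j>k}\theta_j\le2\theta_{k+1}\le\theta_k$.

### Coding

Let $T$ be the set of finite block sequences $t=(f_1,\dots,f_m)$, $m\ge0$, with rational coordinates. Write $t|i=(f_1,\dots,f_i)$ and $\operatorname{supp}t=\bigcup_i\operatorname{supp}f_i$. Since $\kappa\le\mathfrak c$, there is an injection $r:T\to2^\omega$.

For finite $F\subseteq\kappa$, the set $T_F=\{t\in T:\operatorname{supp}t\subseteq\operatorname{cl}F\}$ is countable. Write it as an increasing union of finite sets $T_{F,d}$, $d<\omega$. For $t=(f_1,\dots,f_m)$ with $m\ge1$, choose $\nu(t)<\omega$ such that
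$$F\subseteq\operatorname{supp}f_m\ \text{ and }\ t|(m-1)\in T_F\quad\Longrightarrow\quad t|(m-1)\in T_{F,\nu(t)}.\tag{1}$$

The *pattern* of a sequence $t$ of length $m$ is
$$\big(\nu(t|i),\ r(t|i){\restriction}m\big)_{1\le i\le m}.$$
It determines the patterns of all initial segments of $t$. There are countably many patterns. Number them injectively by odd integers $\ge3$, so that patterns of proper initial segments receive smaller numbers. Let $\sigma(t)$ be the number of the pattern of $t$.

The numbers $\sigma(t)$ are called *codes*. The *predecessors* of $\sigma(t)$ are the codes $\sigma(t|i)$ for $0\le i<m$. The *weight* of the term $f_i$ of $t$ is $\sigma(t|(i-1))$. Thus weights increase along $t$, and the predecessors of a weight are exactly the earlier weights. For an interval $I$ of integers, the *segment* $t_I$ is the sum of the terms of $t$ with weights in $I$.

For $L\ge1$, let $\mathcal P_L$ be the partition of the codes $\ge L$ according to their sets of predecessors below $L$. Such a set is empty or is determined by its maximum, so $|\mathcal P_L|\le L$. All weights $\ge L$ of a given $t$ lie in one class.

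### The implicit equation

Let $\mathcal L$ be the set of sequences $\mathbf N=(N_k)_{k\ge0}$ of norms on $c_{00}$ such that
$$\|\cdot\|_\infty\le N_{k+1}\le N_k\le\|\cdot\|_2$$
and $N_k(Wx)\le N_k(x)$ for every window $W$. It is a complete lattice in the pointwise order. Given $\mathbf N\in\mathcal L$, put
$$|x|_j=\theta_jV_{n_j}N_j(x)\qquad(j\ge1).$$
Call $t\in T$ *special* if each term $f_i$, with weight $j$, satisfies the following for all $x$:

- **(S1)** $|f_i(x)|\le|x|_j$.
- **(S2)** $|f_i(Rx)|\le\theta_j|x|_j$ for every closed $R\not\supseteq\operatorname{supp}(t|(i-1))$.

For $U\in\mathcal P_L$, define
$$S_U(x)=\max\Big\{\sup_{j\in U}|x|_j,\ \tfrac13\sup|t_I(Wx)|\Big\},\qquad \Lambda_L(x)=\Big(\sum_{U\in\mathcal P_L}S_U(x)^2\Big)^{1/2}.$$
The second supremum ranges over windows $W$ and over segments $t_I$ of special sequences such that all terms of $t_I$ have weights in $U$. By (S1),
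$$\Lambda_L(x)\le\sum_{j\ge L}|x|_j\le\rho\|x\|_2.\tag{2}$$

Consider the equations
$$N_k(x)=\max\Big\{\|x\|_\infty,\ \sup_{j\ge1}\theta_jV_{n_j}N_{\max(j,k)}(x),\ \sup_{L>k}\Lambda_L(x)\Big\}\qquad(k\ge0).\tag{3}$$
Their right-hand sides define a map $\mathcal L\to\mathcal L$. This map preserves order, because enlarging the norms weakens (S1) and (S2). By the Knaster–Tarski theorem, (3) has a solution, which we fix.

Write $\|x\|=N_0(x)$ and $V_n=V_nN_0$. Let $Y$ be the completion of $(c_{00},\|\cdot\|)$.

### First properties

We have $|x|_j\le N_j(x)$ and $|x|_j\le\theta_jV_{n_j}(x)$.

If $L\le M$, each class of $\mathcal P_M$ lies in one class of $\mathcal P_L$. Deleting the terms of weight less than $M$ gives, for $U\in\mathcal P_L$,
$$S_U(x)\le\sum_{j\in U,\,j<M}|x|_j+\max_{U'\in\mathcal P_M,\,U'\subseteq U}S_{U'}(x),$$
where an empty maximum is zero. Therefore
$$\Lambda_L(x)\le\Lambda_M(x)+\sum_{L\le j<M,\ j\text{ odd}}|x|_j.\tag{4}$$

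Define the high-weight part of the norm by
$$H_j(x)=\max\Big\{\|x\|_\infty,\ \sup_{l>j}|x|_l,\ \sup_{L>j}\Lambda_L(x)\Big\}\le N_j(x).$$
Restriction to a window does not increase any of these seminorms. By (3) and (4),
$$\|x\|\le H_j(x)+\sum_{l\le j}|x|_l,\tag{5}$$
$$\|x\|\le\max\Big\{|x|_j,\ H_j(x)+\sum_{l<j}|x|_l\Big\}\quad\text{if $j$ is even}.\tag{6}$$

**Lemma 3.1.** *If $x_1<\dots<x_{n_j}$, then $\|\sum x_i\|\ge n_j^{-1/j}(\sum\|x_i\|^2)^{1/2}$.*

*Proof.* We first prove $N_{k-1}(x)\le2N_k(x)$ by induction on $|\operatorname{supp}x|$. Consider the terms of (3) for $N_{k-1}$ that do not occur for $N_k$. One is $\Lambda_k(x)\le\Lambda_{k+1}(x)+|x|_k\le2N_k(x)$. The others have the form $\theta_j(\sum_iN_{k-1}(E_ix)^2)^{1/2}$ with $j<k$.

If some $E_ix=x$, such a term is at most $\theta_1N_{k-1}(x)$. Otherwise it is at most $2N_k(x)$, by induction and (3). So $N_{k-1}(x)\le\max\{2N_k(x),\theta_1N_{k-1}(x)\}$, which proves the claim.

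Now $\|\sum x_i\|\ge|\sum x_i|_j\ge\theta_j2^{-j}(\sum\|x_i\|^2)^{1/2}$. Apply (P2). ∎

A *branch* is an infinite sequence $b=(f_i)$ whose finite initial segments are all special. We also write $b$ for the functional $x\mapsto\sum_if_i(x)$. It belongs to $Y^*$ and has norm at most $3$.

**Lemma 3.2.** *If $b^1,\dots,b^d$ are distinct branches, then for all sufficiently large $L$,*
$$\sum_{i\le d}|b^i_{[L,\infty)}(x)|^2\le9\|x\|^2\qquad(x\in c_{00}).$$

*Proof.* Since $r$ is injective, the codes $\sigma(b^i|m)$, $i\le d$, are distinct for large $m$. So for large $L$ the tails $b^i_{[L,\infty)}$ have their weights in distinct classes of $\mathcal P_L$. The sum is then at most $9\Lambda_L(x)^2$. ∎

## 4. Local norming functionals

In Hilbert space, the functional norming a vector is small on any set of coordinates where the vector is small. Our norms have an approximate version of this property for closed sets.

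**Lemma 4.1.** *For every $k\ge0$ and $x\in c_{00}$ there is $f\in c_{00}$ such that $f(x)\ge N_k(x)^2/11$ and*
$$|f(Ry)|\le\big(N_k(Rx)+\theta_kN_k(x)\big)N_k(y)$$
*for all closed $R$ and all $y\in c_{00}$.*

*Proof.* Fix $k$. For a seminorm $q$, let $\lambda(q,x)$ be the supremum of $f(x)$ over all $f\in c_{00}$ satisfying
$$|f(Ry)|\le\big(q(Rx)+\theta_kq(x)\big)q(y)\quad\text{for all }R,y.\tag{7}$$
Define the defect $d(q,x)=q(x)^2-10\lambda(q,x)$. It obeys these rules.

1. If $q=\sup_aq_a$, then $d(q,x)\le\sup_ad(q_a,x)$, because $\lambda$ is increasing in $q$.
2. If $q^2=\sum_ia_i^2q_i^2$ is a finite sum, then $d(q,x)\le\sum_ia_i^2d(q_i,x)$. Indeed, if $f_i$ satisfies (7) for $q_i$, then $\sum a_i^2f_i$ satisfies it for $q$, by Cauchy–Schwarz.
3. If $q'(y)=q(Ey)$, then $d(q',x)\le d(q,Ex)$. To see this, replace $f$ by $Ef$.
4. If $q(y)=|y(\alpha)|$, then $d(q,x)\le0$, as witnessed by $f=x(\alpha)e_\alpha$.

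Let $\Delta\in[0,1]$ be least such that $d(N_l,x)\le\Delta\|x\|_2^2$ for all $l\ge k$ and all $x$. It suffices to prove $\Delta=0$. Rules 1–3 give
$$d(\theta_jV_{n_j}N_l,x)\le\theta_j^2\Delta\|x\|_2^2\qquad(l\ge k).\tag{8}$$

We claim that for $L>k$, $U\in\mathcal P_L$ and $q=S_U$,
$$d(q,x)\le\sum_{j\in U}\theta_j^2\Delta\|x\|_2^2.\tag{9}$$
If $q(x)=\sup_{j\in U}|x|_j$, this follows from (8) and the monotonicity of $\lambda$.

Otherwise $q(x)>0$, and there are a window $W$ and a segment $g$ of a special sequence, with weights in $U$, such that $|g(Wx)|\ge2.9\,q(x)$. Each term of $g$ contributes at most $q(x)$ in absolute value. Let $g'$ be the shortest initial part of $g$ with $|g'(Wx)|\ge q(x)$, and put $g''=g-g'$. Then $|g'(Wx)|\le2q(x)$, so $|g''(Wx)|\ge0.9\,q(x)$. For a suitable sign, the functional
$$f=\pm\tfrac19q(x)\,Wg''$$
satisfies $f(x)\ge q(x)^2/10$. We check (7).

- If $R\supseteq\operatorname{supp}g'$, then $q(Rx)\ge q(x)/3$. Also $|g''(WRy)|\le3q(y)$. Hence $|f(Ry)|\le q(Rx)q(y)$.
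- If $R\not\supseteq\operatorname{supp}g'$, then (S2) applies to every term of $g''$. Hence $|g''(WRy)|\le\sum_{j\in U}\theta_j|y|_j\le\theta_kq(y)$.

So $d(q,x)\le0$ in this case, and (9) is proved.

Apply the rules to (3), using (8) and (9). We obtain $\Delta\le\Delta\sum_{j\ge1}\theta_j^2$. Thus $\Delta=0$. ∎

## 5. Averages

For even $j\ge2$, call a nonzero $z\in c_{00}$ a *$(C,j)$-vector* if
$$V_{n_{j-1}}(z)\le C\quad\text{and}\quad H_j(z)\le\theta_jC.$$

Given a sum $x=x_1+\dots+x_n$ of a block sequence, let $\#E$ be the number of $i$ with $Ex_i\ne0$. If $E_1<\dots<E_m$ are subintervals of $E$ that meet $\operatorname{supp}x$, then
$$\sum_r(\#E_r-1)\le\#E.\tag{10}$$

In this section, $j\ge2$, $n=n_j$, $x=x_1+\dots+x_n$ is the sum of a block sequence, and
$$z=\frac{x}{\theta_j\sqrt n}.$$
Put $c=1$ if $j$ is even and $c=2$ if $j$ is odd.

**Lemma 5.1.** *Suppose that $H_j(x)\le2C$ and that $V_n(Ex)\le C\sqrt{\#E}$ for every $E$. Then $H_j(z)\le\theta_jC$ and $V_{n_{j-1}}(z)\le c(1+8^{-j})C$.*

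*Proof.* Assume $C=1$. The first assertion follows from (P2). Let $m=n_{j-1}$, take $\beta$ from (P3), and put $\alpha=\frac12-\beta>0$. Thus $m^{1-2\alpha}=2$. By (6) for even $j$, and by (5) for odd $j$,
$$\|Ex\|\le\max\big\{c\theta_j\sqrt{\#E},\ 4+2\rho V_m(Ex)\big\}.\tag{11}$$

Put $\psi(k)=\max\{c\theta_j\sqrt k,\ mk^\alpha\}$. Let $M$ be least such that $\|Ex\|\le M\psi(\#E)$ for all $E$. We show that $M\le1$.

If $k=\#E\le m$, then $\|Ex\|\le\sqrt k\le\psi(k)$. Suppose $k>m$. For $E_1<\dots<E_m$ inside $E$, (10) gives $\sum\#E_r\le2k$. By concavity,
$$\sum_r\psi(\#E_r)^2\le2c^2\theta_j^2k+m^2m^{1-2\alpha}(2k)^{2\alpha}\le6\psi(k)^2.$$
So $V_m(Ex)\le\sqrt6M\psi(k)$. Since $4\le\psi(k)/2$ and $2\rho\sqrt6\le1/2$, (11) yields $M\le\max\{1,(1+M)/2\}$. Hence $M\le1$.

It follows that $V_m(x)^2\le c^2\theta_j^2(n+m)+m^3n^{2\alpha}$. Divide by $\theta_j^2n$ and use (P3). ∎

**Lemma 5.2.** *Suppose that each $x_i$ is a $(C,j_i)$-vector, where the $j_i\ge j+2$ are distinct. Then*
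$$H_j(z)\le\theta_j(1+8^{-j})C,\qquad V_{n_{j-1}}(z)\le c(1+8^{-j})^2C.$$

*Proof.* Assume $C=1$, and put $\tau=2n\theta_{j+1}\le1$. We have $|x_i|_l\le\theta_l$ for $l<j_i$, and $H_{j_i}(x_i)\le\theta_{j_i}$. As $j_i$ is even, (4) gives $\Lambda_L(x_i)\le2\theta_{j+1}$ for all $L>j$. The same bound holds for $\|x_i\|_\infty$, and for $|x_i|_l$ when $l>j$ and $l\ne j_i$. Since the $j_i$ are distinct,
$$H_j(Ex)\le\max_i\|Ex_i\|+\tau\le2,\qquad\Lambda_L(Ex)\le\tau\quad(L>j).$$
Using (3) and (4), we get
$$\|Ex\|\le\max\big\{\max_i\|Ex_i\|,\ \rho V_n(Ex)\big\}+\tau.\tag{12}$$

Put $D_m(E)=(\sum_iV_m(Ex_i)^2)^{1/2}$. For $E_1<\dots<E_n$ inside $E$, we have $\sum_rD_m(E_r)^2\le D_{mn}(E)^2$. We claim that for all $d\ge0$ and all $E$,
$$\|Ex\|\le\max\{1,\rho^d\sqrt n\}\,D_{n^d}(E)+n^d\tau.\tag{13}$$
For $d=0$ this is Cauchy–Schwarz. If (13) holds for $d$, then
$$V_n(Ex)\le\max\{1,\rho^d\sqrt n\}\,D_{n^{d+1}}(E)+n^{d+1/2}\tau.\tag{14}$$
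Substituting this into (12) proves (13) for $d+1$.

Take $d=n$ in (14). By (P2), $D_{n^{n+1}}(E)\le\sqrt{\#E}$. By (P1), it follows that $V_n(Ex)\le(1+8^{-j})\sqrt{\#E}$. Apply Lemma 5.1. ∎

For $j\ge2$, set
$$C_j=30\prod_{l\ge j}(1+8^{-l})^2\le32.$$
If the $x_i$ in Lemma 5.2 are $(C_{j_i},j_i)$-vectors, then $\|z\|\le64$, and $z$ is a $(C_j,j)$-vector when $j$ is even. Even averages can therefore be iterated any number of times.

## 6. Good vectors in every block subspace

**Proposition 6.1.** *Let $j\ge2$ be even. The linear span of every infinite block sequence contains a $(C_j,j)$-vector $z$ with $N_j(z)\ge1/2$.*

*Proof.* **Step 1: a preliminary sequence.** By Krivine's theorem [16], there is $p\in[1,\infty]$ such that, for every $n$, the span contains $u_1<\dots<u_n$ with
$$\|a\|_p\le\Big\|\sum a_iu_i\Big\|\le\tfrac32\|a\|_p\qquad(a\in\mathbb R^n).$$
Lemma 3.1 forces $p\le2$. For $n=3m$ and $y=\sum u_i$, (10) gives $V_m(y)\le\frac32(n+m)^{1/p}\le2\|y\|$. Applying this to tails, we find a normalized block sequence $(y_i)$ in the span with $V_i(y_i)\le2$.

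We may assume that $(b(y_i))_i$ converges for every branch $b$. Indeed, by Lemma 3.2, along any subsequence at most $9q^2$ branches have limits of modulus at least $1/q$. For $q=1,2,\dots$ in turn, pass to a subsequence maximizing the number of such branches. Every other branch then has $\limsup|b(y_i)|<1/q$. Now diagonalize.

Take $x_i=y_{2i}-y_{2i+1}$. Then $1\le\|x_i\|\le2$, and $b(x_i)\to0$ for every branch $b$. After passing to a subsequence, there are finite intervals of integers $I_1<I_2<\cdots$ such that
$$V_{n_l}(x_i)\le4\ \text{ for }l\le\min I_i,\qquad\sum_{l>\max I_i}|x_i|_l\le2^{-i}.$$
Consequently, for every $k$,
$$\sum_{l>k,\ l\notin I_i}|x_i|_l\le8\theta_{k+1}+2^{-i}.\tag{15}$$
We may also assume that $h_U=\lim_iS_U(x_i)$ exists for all $L$ and all $U\in\mathcal P_L$. Then $\sum_{U\in\mathcal P_L}h_U^2\le4$.

**Step 2: special sequences act on few $x_i$.** We prove the following claim.

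> For every $\varepsilon>0$, every infinite set of indices has an infinite subset $M$ such that each special $t$ satisfies $|t_{I_i}(x_i)|\ge\varepsilon$ for at most two $i\in M$.

Suppose not. By Ramsey's theorem there is an infinite $M$ such that, for all $h<i<k$ in $M$, some special $t^{hik}$ satisfies this inequality at each of $h,i,k$. We may assume that $2\sum_{l\in I_i}\theta_l<\varepsilon$ for $i\in M$.

The weights of $t^{hik}$ in $I_k$ belong to a class $U\in\mathcal P_{\min I_k}$ with $S_U(x_k)\ge\varepsilon/3$. For each $k$ there are at most $36/\varepsilon^2$ such classes. Enumerate them and apply Ramsey's theorem again. We may then assume that the set $\Omega_k$ of weights of $t^{hik}$ below $I_k$ depends only on $k$.

Along an infinite set $K\subseteq M$, the sets $\Omega_k$ converge pointwise to a set $\Omega$. This set meets each $I_h$, $h\in M$, so it is infinite. Enumerate it as $w_0<w_1<\cdots$. For each $m$ and each $h<i$ in $M$,
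$$\sigma(t^{hik}|m)=w_m\quad\text{for all large }k\in K.\tag{16}$$

Fix $h<i$ in $M$. The sequence $t=t^{hik}$ has a term $f_m$, of some weight $l\in I_i$, with $|f_m(x_i)|>2\theta_l\ge\theta_l|x_i|_l$. Put $F=\operatorname{supp}f_m\cap\operatorname{supp}x_i$ and $R=\operatorname{cl}F$. Since $f_m(x_i)=f_m(Rx_i)$, condition (S2) forces $t|(m-1)\in T_F$. By (1),
$$t|(m-1)\in T_{F,\nu(t|m)}.$$
There are finitely many possibilities for $F\subseteq\operatorname{supp}x_i$ and for $m\le\max I_i$. For large $k\in K$, the number $\nu(t|m)$ is determined by $w_m$. Hence one special sequence $s^{hi}$, with $\sigma(s^{hi})\in I_i$, is an initial segment of $t^{hik}$ for infinitely many $k\in K$.

For $1\le d\le m$ with $d$ at most the length of $s^{hi}$, (16) shows that $r(s^{hi}|d){\restriction}m$ is determined by $d$ and $w_m$. Since $r$ is injective, all the $s^{hi}$ are initial segments of a single sequence $b$. Their codes are unbounded, so $b$ is infinite and is a branch.

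By construction, $|b_{I_h}(x_h)|\ge\varepsilon$ for every $h\in M$. But $b(x_h)-b_{I_h}(x_h)\to0$, by (15) and because each fixed term of $b$ vanishes on $x_h$ for large $h$. This contradicts $b(x_h)\to0$ and proves the claim.

**Step 3: bounding the high weights.** Let $n=n_j$. Choose $i_1$ with $\min I_{i_1}>j$, and put $M_0=\mathbb N$. Given $i_s$, put $L_s=\max I_{i_s}$ and $\varepsilon_s=1/(nL_s)$. Choose an infinite $M_s\subseteq M_{s-1}$ above $i_s$ that satisfies the claim for $\varepsilon_s$. By removing finitely many elements, arrange that for all $i\in M_s$,
$$2\sum_{l\in I_i}\theta_l\le\varepsilon_s,\qquad S_U(x_i)\le h_U+\varepsilon_s\quad(U\in\mathcal P_L,\ L\le L_s).$$
Let $i_{s+1}=\min M_s$. Put $x=x_{i_1}+\dots+x_{i_n}$. We show that $H_j(x)\le16$.

By (15) and (P1),
$$\sum_{s\le n}\ \sum_{l>j,\ l\notin I_{i_s}}|x_{i_s}|_l\le2.\tag{17}$$
Thus $|x|_l\le4$ for $l>j$. Also $\|x\|_\infty\le2$.

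Fix $L>j$. By (2), the vectors $x_{i_s}$ with $L_s<L$ contribute at most $1$ in total to $\Lambda_L(x)$. If other vectors remain, let $s$ be least with $L_s\ge L$. The vector $x_{i_s}$ contributes at most $2$. It remains to estimate $x'=\sum_{i\in G}x_i$, where $G=\{i_{s+1},\dots,i_n\}\subseteq M_s$.

Write $\varepsilon=\varepsilon_s$. For $U\in\mathcal P_L$, put $o_U=\sum_{i\in G}\sum_{l\in U\setminus I_i}|x_i|_l$. By (17), $\sum_Uo_U\le2$. For $l\in U$ we have $|x'|_l\le o_U+h_U+\varepsilon$.

Let $t_I$ be a segment of a special sequence with weights in $U$, and let $W=E\cap R$. Then
$$|t_I(Wx')|\le o_U+\sum_{i\in G}|t_{I\cap I_i}(Wx_i)|.$$
Divide the terms of $t_I$ into three groups.

- The first group consists of the terms that come after some term of $t$ whose support is not contained in $R$. By (S2), they contribute at most $n\varepsilon$ to the last sum.
- Among the remaining terms, those supported in $W$ form a segment $t_{I'}$. All but at most two intervals $I_i$ are contained in $I'$ or disjoint from it. By the claim, $|t_{I'\cap I_i}(x_i)|<\varepsilon$ for all but at most four $i\in G$. This group contributes at most $n\varepsilon+12(h_U+\varepsilon)$.
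- At most three other terms have supports meeting $W$: one at each end of $E$, and the first term not supported in $R$. They contribute at most $3(h_U+\varepsilon)$.

Since $n\ge15$, we obtain $S_U(x')\le o_U+5h_U+n\varepsilon$. There are at most $L\le L_s$ classes, so $\Lambda_L(x')\le2+10+1$. This proves $H_j(x)\le16$.

**Step 4: conclusion.** Let $B$ be least such that $\|Ex\|\le B\sqrt{\#E}$ for all $E$. Consider $n$ successive subintervals of $E$. Those meeting just one summand contribute at most $16\,\#E$ to the sum of squared norms, because $V_n(x_{i_s})\le4$. By (10), the others contribute at most $2B^2\#E$. So
$$V_n(Ex)\le(4+\sqrt2B)\sqrt{\#E}.$$
By (5), $B\le16+\rho(4+\sqrt2B)$. Hence $B\le17$ and $V_n(Ex)\le30\sqrt{\#E}$. Lemma 5.1 shows that $z=x/(\theta_j\sqrt n)$ is a $(C_j,j)$-vector.

Finally, (5) gives $N_j(x_{i_s})\ge H_j(x_{i_s})\ge1-4\rho\ge1/2$. Therefore $N_j(z)\ge|z|_j\ge1/2$. ∎

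## 7. Extending special sequences

This is the only place where the chain condition on closed sets is used. The *height* of an infinite block sequence is the least ordinal containing all its supports.

**Proposition 7.1.** *Let $Y_0$ be the linear span of an infinite block sequence of height $\gamma$. There are $\delta>0$ and a closed set $A$, with $A\cap\gamma$ cofinal in $\gamma$, such that the following holds.*

*For every special $t$ supported in $A\cap\gamma$ and every $\beta<\gamma$, there are $g\in c_{00}$ and $z\in Y_0$, both supported in $(\beta,\gamma)$, such that*
$$\operatorname{supp}g\subseteq A,\qquad t^\frown g\text{ is special},\qquad\|z\|\le64,\qquad g(z)\ge\delta.$$

*Proof.* **Step 1: a minimal closed set.** By Proposition 6.1, $Y_0$ contains a block sequence $(z_n)$ of height $\gamma$ consisting of $(C_{k_n},k_n)$-vectors, where $k_1<k_2<\cdots$ and $N_{k_n}(z_n)\ge1/2$. Let $E_n$ be the least interval containing $\operatorname{supp}z_n$.

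Choose a closed set $A$ that is minimal subject to
$$\limsup_nN_{k_n}(Az_n)>0.$$
Pass to a subsequence with $\inf_nN_{k_n}(Az_n)>0$. Then $A\cap\gamma$ is cofinal in $\gamma$. By minimality, $N_{k_n}((R\cap A)z_n)\to0$ for every closed $R\not\supseteq A$.

Apply Lemma 4.1 to $k_n$ and $Az_n$ to obtain $f_n$. Put $g_n=\frac1{50}(A\cap E_n)f_n$ and
$$a_n(R)=\sup\{|g_n(Ry)|:N_{k_n}(y)\le1\}.$$
Then $\inf_ng_n(z_n)>0$, and
$$a_n(R)\le\tfrac1{50}\big(N_{k_n}((R\cap A)z_n)+32\theta_{k_n}\big)\le\tfrac23.$$
Make each $g_n$ rational by a perturbation within its support, with $\ell_1$-norms sufficiently small and tending to zero. For some $\delta>0$ we then have
$$g_n(z_n)\ge\delta,\qquad a_n\le1,\qquad a_n(R)\to0\ \text{ for every closed }R\not\supseteq A.\tag{18}$$
Each $a_n$ is continuous in $R$, since it depends only on $R\cap\operatorname{supp}g_n$.

**Step 2: packets.** We now turn the pointwise convergence in (18) into a uniform estimate. A *packet* is a triple $(z,g,\mu)$ with an even *level*, where $\mu$ is a finitely supported probability on $\mathbb N$. Packets are generated as follows.

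The triple consisting of $z_n$, $g_n$ and the point mass at $n$ is a packet of level $k_n$. Next let $j\ge2$, and let $(z^i,g^i,\mu^i)$, $i\le n_j$, be packets with distinct levels $\ge j+2$ and $\operatorname{supp}\mu^1<\operatorname{supp}\mu^2<\cdots$. Their *$j$-average* is
$$z=\frac1{\theta_j\sqrt{n_j}}\sum_iz^i,\qquad g=\frac{\theta_j}{\sqrt{n_j}}\sum_ig^i,\qquad\mu=\frac1{n_j}\sum_i\mu^i.$$
If $j$ is even, this is a packet of level $j$.

By induction, every packet and every average has these properties. The vector $z$ lies in $Y_0$. The functional $g$ is rational and supported in $A$. Both are supported in $\bigcup_{n\in\operatorname{supp}\mu}E_n$, and $g(z)\ge\delta$. By Section 5, $\|z\|\le64$, and $z$ is a $(C_j,j)$-vector for a packet of level $j$.

Put $a_\mu(R)=(\sum_n\mu(n)a_n(R)^2)^{1/2}$. Then
$$|g(Ry)|\le a_\mu(R)N_j(y)\quad\text{for a packet of level }j,$$
and
$$|g(Ry)|\le a_\mu(R)|y|_j\quad\text{for a $j$-average}.\tag{19}$$
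For the initial packets, the first inequality is the definition of $a_n$. For the induction step, choose successive intervals $E^i\supseteq\operatorname{supp}g^i$. Since the norms $N_l$ decrease with $l$,
$$|g(Ry)|\le\theta_jn_j^{-1/2}\sum_ia_{\mu^i}(R)N_j(E^iy)\le a_\mu(R)|y|_j\le a_\mu(R)N_j(y).$$

**Step 3: a Pták-type lemma** (compare [20]). Let $\mathcal F$ be a nonempty family of finite subsets of $\mathbb N$ that is closed under subsets and is well-founded as a tree under end-extension. We claim:

> For all $\varepsilon>0$ and $K\in\mathbb N$, some packet of level at least $K$ has $\operatorname{supp}\mu\subseteq(K,\infty)$ and $\mu(F)\le\varepsilon$ for all $F\in\mathcal F$.

Use induction on the rank of the tree. The case $\mathcal F=\{\emptyset\}$ is clear. Otherwise, for each $K'$, consider
$$\mathcal F_{K'}=\{\emptyset\}\cup\{F\subseteq(K',\infty):\{n\}\cup F\in\mathcal F\text{ for some }n\le K'\}.$$
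It is a finite union of trees of smaller rank than $\mathcal F$, so it has smaller rank.

Choose an even $j\ge\max(K,2)$ with $n_j\ge2/\varepsilon$. Choose $n_j$ packets successively. To obtain the $i$th, apply the induction hypothesis to $\mathcal F_{K_i}$, $\varepsilon/2$ and $K_i$, where $K_i$ exceeds $j+2$, all earlier levels, and the supports of all earlier measures.

Let $F\in\mathcal F$. If $F$ meets $\operatorname{supp}\mu^i$ and $i'>i$, then $F\cap\operatorname{supp}\mu^{i'}\in\mathcal F_{K_{i'}}$. So the $j$-average satisfies $\mu(F)\le1/n_j+\varepsilon/2\le\varepsilon$.

**Step 4: the extension.** Given $t$ and $\beta$, let $j=\sigma(t)$. The family $\mathcal K$ of closed sets $R\not\supseteq\operatorname{supp}t$ is compact, since $\operatorname{supp}t$ is finite. Let $\mathcal F$ consist of $\emptyset$ and all finite $F$ for which some $R\in\mathcal K$ has $a_n(R)\ge\theta_j/2$ for every $n\in F$.

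This tree is well-founded. Otherwise compactness gives $R\in\mathcal K$ with $a_n(R)\ge\theta_j/2$ for infinitely many $n$. As $\operatorname{supp}t\subseteq A$, this contradicts (18).

By Step 3 we can form a $j$-average $(z,g,\mu)$, with $z$ and $g$ supported above $\beta$ and $\operatorname{supp}t$, such that $\mu(F)\le\theta_j^2/2$ for all $F\in\mathcal F$. For $R\in\mathcal K$,
$$a_\mu(R)^2\le\theta_j^2/2+\theta_j^2/4\le\theta_j^2.$$
Also $a_\mu(\kappa)\le1$. By (19), $g$ satisfies (S1) and (S2), so $t^\frown g$ is special. ∎

**Corollary 7.2.** *In this situation, every special $t$ supported in $A\cap\gamma$ extends to continuum many branches supported in $\gamma$ whose restrictions to $Y_0$ are at mutual distance at least $\delta/64$.*

*Proof.* Enumerate the nonempty finite binary strings $v$ in order of length. Use Proposition 7.1 to choose pairs $(g_v,z_v)$, each supported above $t$ and all earlier pairs, such that $t^\frown(g_{v|1},\dots,g_v)$ is special. For $\xi\in2^\omega$, let $b_\xi=t^\frown(g_{\xi|1},g_{\xi|2},\dots)$. Then $b_\xi(z_v)\ge\delta$ if $v\subset\xi$, and $b_\xi(z_v)=0$ otherwise. ∎

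## 8. The counterexamples

Call a set $\mathfrak B$ of branches *rich* if the following holds for every infinite block sequence, with span $Y_0$ and height $\gamma$: the members of $\mathfrak B$ supported in $\gamma$ restrict to a nonseparable subset of $Y_0^*$. By Corollary 7.2, the set of all branches is rich.

**Lemma 8.1.** *If $\mathfrak B$ is rich and $Z\subseteq Y$ is a closed infinite-dimensional subspace, then $\{b|_Z:b\in\mathfrak B\}$ is nonseparable.*

*Proof.* Let $P_\alpha$ be the projection onto the coordinates below $\alpha$. Let $\gamma\le\kappa$ be least such that $P_\gamma$ is bounded below on some closed infinite-dimensional $Z_1\subseteq Z$. Then $\gamma$ is a limit ordinal, and no $P_\beta$ with $\beta<\gamma$ is bounded below on $Z_1$.

We can therefore choose $u_n\in Z_1$ and a block sequence $(v_n)$ supported in $\gamma$ with $\|P_\gamma u_n\|=1$ and $\|P_\gamma u_n-v_n\|\le2^{-n}$. Let $Y_1$ be the closed span of $(v_n)$. The formula $Kv_n=P_\gamma u_n-v_n$ defines a compact operator $K:Y_1\to Y$. Hence $Jv_n=u_n$ defines a bounded operator $J:Y_1\to Z$, with $P_\gamma J=\mathrm{id}+K$.

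For $b$ supported in $\gamma$, we have $b|_{Y_1}=J^*(b|_Z)-K^*b$. Since $K^*$ has separable range, the lemma follows from richness. ∎

Let $Y_*$ be the norm closure of $c_{00}$ in $Y^*$.

**Lemma 8.2.** *Evaluation is an isomorphism from $Y$ onto $(Y_*)^*$. Hence $Y^{**}=Y\oplus Y_*^\perp$.*

*Proof.* Evaluation is bounded below, by Lemma 4.1 with $k=0$ and $R=\kappa$. Given $\Phi\in(Y_*)^*$, we show by induction on $\alpha\le\kappa$ that $f\mapsto\Phi(f\circ P_\alpha)$ is evaluation at some $y_\alpha\in Y$. Successor steps are immediate.

At a limit $\alpha$, the net $(y_\beta)_{\beta<\alpha}$ is bounded, and $y_{\beta'}-y_\beta$ is supported in $[\beta,\beta')$. If the net were not Cauchy, there would be $\beta_1<\beta_2<\cdots$ with $\inf_i\|y_{\beta_{i+1}}-y_{\beta_i}\|>0$. This contradicts Lemma 3.1, which extends to $Y$ by continuity. The limit of the net is the required $y_\alpha$. ∎

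The following change of predual is adapted from [19]; see also [1].

**Proposition 8.3.** *If there is a rich set $\mathfrak B$ with $|\mathfrak B|\le\kappa$, then there is a Banach space $X$ with $X^*\cong Y$ that has no separable quotient.*

*Proof.* Let $Q:Y^*\to Y^*/Y_*$ be the quotient map, and identify the dual of its range with $Y_*^\perp$. By Lemma 3.2, $\|\sum a_bQb\|\le3\|a\|_2$ for finite sums over distinct branches. Since $\|\cdot\|\le\|\cdot\|_2$, every $\varphi\in Y^*$ satisfies $\sum_\alpha\varphi(e_\alpha)^2\le\|\varphi\|^2$.

Fix an injection $\iota:\mathfrak B\to\kappa$, and define
$$B\varphi=\tfrac16\sum_{b\in\mathfrak B}\varphi(e_{\iota(b)})\,Qb,\qquad X=\ker(Q-B)\subseteq Y^*.$$
Then $\|B\|\le1/2$. For $h\in Y_*^\perp$, the family $(h(b))_b$ is square summable, and
$$B^*h=\tfrac16\sum_{b\in\mathfrak B}h(b)e_{\iota(b)}\in Y.$$
The adjoint $h\mapsto h-B^*h$ of $Q-B$ is bounded below. By the closed range theorem,
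$$X^\perp=\{h-B^*h:h\in Y_*^\perp\}.$$
Lemma 8.2 now gives $Y^{**}=Y\oplus X^\perp$. So evaluation is an isomorphism from $Y$ onto $X^*$.

If $h-B^*h\in X^\perp$ also annihilates $Y_*$, then $B^*h\in Y\cap Y_*^\perp=\{0\}$. Thus $h(b)=0$ for all $b\in\mathfrak B$. By Hahn–Banach,
$$\mathfrak B\subseteq\overline{X+Y_*}.\tag{20}$$

Suppose that $X/M$ is separable and infinite-dimensional. Choose a separable closed infinite-dimensional $Z\subseteq Y$ that annihilates $M$. The restriction map $X\to Z^*$ factors through $X/M$, so its range is separable. The restriction map $Y_*\to Z^*$ also has separable range, since $Z$ is supported on countably many coordinates. By (20), $\{b|_Z:b\in\mathfrak B\}$ is separable. This contradicts Lemma 8.1. ∎

**Proof of Theorem A.** Suppose that $\mathrm{Fr}(\mathfrak c)$ fails. Take $\kappa=\mathfrak c$ and the algebra of Lemma 2.1. The set of all branches is rich and has size at most $\mathfrak c^{\aleph_0}=\mathfrak c$. Proposition 8.3 gives a counterexample to SQP. The remaining assertions follow from (F1), the inequality $\mathfrak c\ne\aleph_\omega$, and Lemma 2.2. ∎

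**Proof of Theorem D.** Take $\kappa=\omega_1$, with unary operations whose values at $\alpha$ enumerate $\alpha+1$. The closed sets are the initial segments. In Proposition 7.1 we therefore have $A\supseteq\gamma$.

For a countable limit ordinal $\gamma$, the branches supported in $\gamma$ form a nonempty Polish space $\mathcal B_\gamma$, with basic open sets given by finite initial segments. Choose a nonmeagre subset of $\mathcal B_\gamma$ of size at most $\aleph_1$. Let $\mathfrak B$ be the union of these sets.

Let $Y_0$ be the span of a block sequence of height $\gamma$, and take $\delta$ from Proposition 7.1. By (S1), $b\mapsto b(y)$ is continuous for each $y\in c_{00}$. Thus, for $\varphi\in Y_0^*$, the set
$$\{b\in\mathcal B_\gamma:\|b|_{Y_0}-\varphi\|\le\delta/200\}$$
is closed. It has empty interior by Corollary 7.2. So every subset of $\mathcal B_\gamma$ whose restrictions to $Y_0$ form a separable set is meagre. Hence $\mathfrak B$ is rich.

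Proposition 8.3 gives a space $X$ with no separable quotient. It is nonseparable, and its density is at most that of $X^*\cong Y$, which is $\aleph_1$. ∎

## 9. The positive direction

For $Z\subseteq X^*$, let $X|_Z$ be the image of $X$ in $Z^*$ under evaluation. We use three known results.

- **(B1)** If $X|_Z$ is separable for some closed infinite-dimensional $Z\subseteq X^*$, then $X$ has a separable quotient. This comes from the method of [13]; it is stated and proved in [19, §2].
- **(B2)** If $X^*$ contains an infinite unconditional basic sequence, then $X$ has a separable quotient [12], [2, Proposition 16].
- **(B3)** If $Z$ is separable and does not contain $\ell_1$, every element of $Z^{**}$ is the weak\* limit of a sequence in $Z$ [18].

Let $\operatorname{cov}(\mathcal N)$ be the least number of null sets that cover $[0,1]$. The next argument follows [19, §3].

**Lemma 9.1.** *If $X$ has no separable quotient and $Z\subseteq X^*$ is closed and infinite-dimensional, then $X|_Z$ has density at least $\operatorname{cov}(\mathcal N)$.*

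*Proof.* Suppose that $D\subseteq X$ has size less than $\operatorname{cov}(\mathcal N)$ and has dense image in $X|_Z$. By Dvoretzky's theorem, choose $u_{n,i}\in Z$, $i\le4^n$, with $\|a\|_2\le\|\sum_ia_iu_{n,i}\|\le2\|a\|_2$.

For $x\in X$, the mean of $|u_{n,i}(x)|$ over $i$ is at most $2^{1-n}\|x\|$. So $\sum_n|u_{n,i_n}(x)|<\infty$ for almost every sequence $(i_n)$. One sequence works for all $x\in D$. Put $g_n=u_{n,i_n}$.

The sequence $(g_n)$ is seminormalized and weak\* null, so we may assume it is basic. On its closed span $Z'$, each $x\in D$ acts as an absolutely convergent series of coefficient functionals. By density, $X|_{Z'}$ lies in the closed span of those functionals. This contradicts (B1). ∎

**Proof of Theorem B.** Force over $\mathbf V$ with the measure algebra of $2^\kappa$, and let $G$ be generic. We use its standard properties. It is ccc and homogeneous. Every real has a name supported on countably many coordinates. Finally, $\operatorname{cov}(\mathcal N)\ge\kappa$ in $\mathbf V[G]$.

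Suppose that SQP fails in the extension. By homogeneity, the trivial condition forces this. Fix names for a counterexample $X$, a separable closed infinite-dimensional $Z\subseteq X^*$, and a dense sequence $(d_n)$ in $Z$. By (B2), $Z$ does not contain $\ell_1$. By Lemma 9.1, $X|_Z$ has density at least $\kappa$.

Code $Z$ by the norms of the rational combinations of the $d_n$. Code $y\in Z^*$ by $(y(d_n))_n$. Using (B3), code $h\in Z^{**}$ by a sequence $(m_n)$ with $d_{m_n}\to h$ weak\*. Being a code for an element of $Z^*$ is a Borel condition relative to the code of $Z$. The relation $h(y)=0$ is Borel in the codes.

*Claim.* In $\mathbf V[G]$ there are nonzero $\varphi_\alpha\in X^*$, $\alpha<\kappa$, such that $\{\alpha:\varphi_\alpha(x)\ne0\}$ is countable for every $x\in X$.

Work in $\mathbf V$. Let $\lambda\le\kappa$ be regular, with $\mu^{\aleph_0}<\lambda$ for all $\mu<\lambda$. It suffices to produce such a family of size $\lambda$. Indeed, if $\kappa$ is regular we can take $\lambda=\kappa$. Otherwise we unite countably many families, of sizes $(2^{\kappa_n})^+$ with infinite $\kappa_n\uparrow\kappa$.

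Fix $I_0\subseteq\kappa$ of size $\aleph_1$ supporting the name for the code of $Z$. Recursively choose names $\dot h_\alpha$ and countable sets $S_\alpha$, for $\alpha<\lambda$, as follows. Put
$$I_\alpha=I_0\cup\bigcup_{\beta<\alpha}S_\beta.$$
The model $\mathbf V[G{\restriction}I_\alpha]$ has fewer than $\lambda$ reals. By Hahn–Banach, it is forced that some element of $Z^{**}$ is nonzero on $X|_Z$ and vanishes on all elements of $Z^*$ with codes in that model. Let $\dot h_\alpha$ name a code for it. Let $S_\alpha$ support both $\dot h_\alpha$ and the name for the code of $Z$.

By the $\Delta$-system lemma, there is $D\subseteq\lambda$ of size $\lambda$ such that $(S_\alpha)_{\alpha\in D}$ is a $\Delta$-system with root $S$. After removing the least element of $D$, we have $S\subseteq I_\alpha$ for all $\alpha\in D$.

Let $\dot y$ be forced to code an element of $Z^*$, and let $K$ be a countable support for it. For all but countably many $\alpha\in D$, we have $K\cap S_\alpha\subseteq S$. For such an $\alpha$, choose a permutation $\pi$ of $\kappa$ that fixes $S_\alpha$ pointwise and sends $K\setminus S_\alpha$ into $I_0$.

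The induced automorphism fixes $\dot h_\alpha$ and the name for the code of $Z$. Hence $\pi\dot y$ is also forced to code an element of $Z^*$. It is supported in $I_\alpha$, so $\dot h_\alpha(\pi\dot y)=0$ is forced. Applying $\pi^{-1}$ shows that $\dot h_\alpha(\dot y)=0$ is forced. The functionals $x\mapsto h_\alpha(x|_Z)$, $\alpha\in D$, prove the claim.

We finish with a free-set argument of the kind used in [7]. In $\mathbf V[G]$, choose for each finite $F\subseteq\kappa$ a countable subset $D_F$ of the unit ball of $X$ that norms $\operatorname{span}\{\varphi_\alpha:\alpha\in F\}$ isometrically. The set
$$\Gamma(F)=\{\alpha:\varphi_\alpha(x)\ne0\text{ for some }x\in D_F\}$$
is countable. By the ccc, there is a function $\Gamma'\in\mathbf V$ with countable values such that $\Gamma(F)\subseteq\Gamma'(F)$ for all $F$.

Apply $\mathrm{Fr}(\kappa)$ in $\mathbf V$ to operations enumerating the values of $\Gamma'$. We get an infinite $I$ with $\Gamma(F)\cap I\subseteq F$ for all finite $F\subseteq I$. For finite $F\subseteq F'\subseteq I$, evaluation on $D_F$ gives
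$$\Big\|\sum_{\alpha\in F}a_\alpha\varphi_\alpha\Big\|\le\Big\|\sum_{\alpha\in F'}a_\alpha\varphi_\alpha\Big\|.$$
Thus $X^*$ contains an infinite unconditional basic sequence. This contradicts (B2). ∎

**Proof of Theorem C.** (1) If SQP holds, then $\mathbf L$ has an $\omega$-Erdős cardinal, by Theorem A. Conversely, by (F3), Theorem B applies to the $\omega$-Erdős cardinal.

(2) Suppose that SQP holds and $\mathfrak c=\aleph_{\omega+1}$. By Theorem A, $\mathrm{Fr}(\aleph_{\omega+1})$ holds. By (F1), the least cardinal with the free subset property is then $\aleph_\omega$, and there is an inner model with a measurable cardinal.

Conversely, start with the model in (F2) and add $\aleph_\omega$ random reals. By Theorem B, SQP holds in the extension. There $\mathfrak c=(\aleph_\omega^{\aleph_0})^{\mathbf V}=\aleph_{\omega+1}$. ∎

**Remark.** The property $\mathrm{Fr}(\mathfrak c)$ is necessary for SQP but not sufficient. The covering argument above shows that ccc forcing preserves $\mathrm{Fr}(\kappa)$. If $\kappa$ is the $\omega$-Erdős cardinal, adding $\kappa$ Cohen reals therefore gives a model of $\mathrm{Fr}(\mathfrak c)$. In that model SQP fails, by Theorem D.

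## References

1. S. A. Argyros, *A description of the space with no separable quotient presented by OpenAI*, arXiv:2611.21328 (2026).
2. S. A. Argyros, P. Dodos, V. Kanellopoulos, *Unconditional families in Banach spaces*, Math. Ann. 341 (2008).
3. S. A. Argyros, J. López-Abad, S. Todorcevic, *A class of Banach spaces with few non-strictly singular operators*, J. Funct. Anal. 222 (2005).
4. I. Ben Yaacov, J. Iovino, *Model theoretic forcing in analysis*, Ann. Pure Appl. Logic 158 (2009).
5. K. Devlin, J. Paris, *More on the free subset problem*, Ann. Math. Logic 5 (1973).
6. C. A. Di Prisco, S. Todorcevic, *A cardinal defined by a polarized partition relation*, Israel J. Math. 109 (1999).
7. P. Dodos, J. López-Abad, S. Todorcevic, *Unconditional basic sequences in spaces of large density*, Adv. Math. 226 (2011); section numbers refer to arXiv:0805.1860.
8. C. J. Eagle, *Omitting types for infinitary $[0,1]$-valued logic*, Ann. Pure Appl. Logic 165 (2014).
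9. W. T. Gowers, *A Banach space not containing $c_0$, $\ell_1$ or a reflexive subspace*, Trans. Amer. Math. Soc. 344 (1994).
10. W. T. Gowers, B. Maurey, *The unconditional basic sequence problem*, J. Amer. Math. Soc. 6 (1993).
11. J. Hagler, *A counterexample to several questions about Banach spaces*, Studia Math. 60 (1977).
12. J. Hagler, W. B. Johnson, *On Banach spaces whose dual balls are not weak-star sequentially compact*, Israel J. Math. 28 (1977).
13. W. B. Johnson, H. P. Rosenthal, *On $w^\ast$-basic sequences and their applications to the study of Banach spaces*, Studia Math. 43 (1972).
14. A. Kanamori, *The Higher Infinite*, 2nd ed., Springer, 2003.
15. P. Koepke, *The consistency strength of the free-subset property for $\omega_\omega$*, J. Symbolic Logic 49 (1984).
16. J.-L. Krivine, *Sous-espaces de dimension finie des espaces de Banach réticulés*, Ann. of Math. 104 (1976).
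17. K. Kuratowski, *Sur une caractérisation des alephs*, Fund. Math. 38 (1951).
18. E. Odell, H. P. Rosenthal, *A double-dual characterization of separable Banach spaces containing $\ell^1$*, Israel J. Math. 20 (1975).
19. OpenAI, *Relative independence of the separable quotient problem*, preprint, 23 September 2026, github.com/openai/math.
20. V. Pták, *A combinatorial lemma on the existence of convex means and its application to weak compactness*, Proc. Sympos. Pure Math. 7 (1963).
21. S. A. Saxon, L. M. Sánchez Ruiz, *Barrelled countable enlargements and the bounding cardinal*, J. London Math. Soc. 53 (1996).
22. Th. Schlumprecht, *An arbitrarily distortable Banach space*, Israel J. Math. 76 (1991).
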